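\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\veb}{\mathbf{b}}
\newcommand{\vecc}{\mathbf{c}}
\newcommand{\veh}{\mathbf{h}}
\newcommand{\vel}{\mathbf{l}}
\newcommand{\vem}{\mathbf{m}}
\newcommand{\vep}{\mathbf{p}}
\newcommand{\veu}{\mathbf{u}}
\newcommand{\vew}{\mathbf{w}}
\newcommand{\vex}{\mathbf{x}}
\newcommand{\vey}{\mathbf{y}}
\newcommand{\vez}{\mathbf{z}}
\newcommand{\zero}{\mathbf{0}}

\begin{document}

\title{\bf N-fold integer programming in linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}
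\maketitle

\begin{abstract}
Hemmecke, Onn and Romanchuk solved $n$-fold integer programs over a fixed
bimatrix in time $O(n^3L)$, where $L$ is the binary length of the data. Later
work lowered this to $n\log^{O(1)}n$. We give a deterministic algorithm that
uses $O(n)$ arithmetic operations, which is optimal. We also minimize any
separable convex function, given by a comparison oracle, over an integer program
with bounded coefficients and bounded dual treedepth in time
$O(\sum_j\log(2+u_j-l_j))$, where $l_j,u_j$ are the bounds on the variables.
This meets the information-theoretic lower bound and refutes a conjecture of
Hunkenschr\"oder, Kouteck\'y, Levin and Vu. Both results come from one
procedure, which turns a feasible point at $\ell_1$-distance $D$ from an optimal
solution into an optimal solution in time linear in $D$ and the number of
variables.
\end{abstract}

\section{Introduction}

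Let $A$ be an integer {\em $(r,s)\times t$ bimatrix}, that is, a pair consisting
of an $r\times t$ block $A_1$ and an $s\times t$ block $A_2$. The {\em $n$-fold
integer programming problem} over $A$ is
\begin{equation}\label{NIP}
\min\left\{\vew\vex\ :\ A^{(n)}\vex=\veb,\ \vel\leq\vex\leq\veu,\
\vex\in\Z^{nt}\right\},
\end{equation}
where
$$A^{(n)}\ :=\ \begin{pmatrix}
A_1&A_1&\cdots&A_1\\ A_2&0&\cdots&0\\ 0&A_2&\cdots&0\\
\vdots&\vdots&\ddots&\vdots\\ 0&0&\cdots&A_2\end{pmatrix}.$$
The variables fall into $n$ {\em bricks} $\vex^i\in\Z^t$, which interact only
through the first $r$ equations. Multicommodity transportation and optimization
over multiway tables have this form; see \cite{Onn} and Section~\ref{sc}.

For fixed $A$, the problem was shown to be polynomial in \cite{DHOW}, with a
degree depending on $A$. Hemmecke, Onn and Romanchuk \cite{HOR} obtained the
bound $O(n^3L)$ for every $A$, where $L$ is the binary length of
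$\vew,\veb,\vel,\veu$. The dependence on $n$ was then made nearly quadratic
\cite{EHK} and nearly linear \cite{JLR,EHKKLO}, and the dependence on $L$ was
removed \cite{KLO}. The best bound known to us is due to Cslovjecsek, Eisenbrand,
Hunkenschr\"oder, Rohwedder and Weismantel \cite{CEHRW}. It is $O(n\log^c n)$
arithmetic operations, where $c$ grows with $r$ and $s$. Linear time is known
when there is no second block, by \cite{EW,Zem}. Recent advances deal with other
aspects, such as large coefficients \cite{CKLPP,Lig}, 4-block programs
\cite{JOW,KLL}, and the dependence on the coefficients when the number of rows is
fixed \cite{CMZ}.

In Section~\ref{ta} we solve (\ref{NIP}) with $O(n)$ arithmetic operations for
every fixed bimatrix (Theorem~\ref{Main}). This is the time it takes to read the
input.

Section~\ref{etno} treats separable convex objectives, for the larger class of
matrices with bounded entries and bounded dual treedepth. This class includes
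tree-fold matrices and $n$-fold matrices with variable $t$. For such programs
with $N$ variables, Hunkenschr\"oder, Kouteck\'y, Levin and Vu \cite{HKLV} gave
an algorithm running in time $O(N\log N\log U)$, where $U$ bounds the entries of
$\veu-\vel$ and $\veb$. They noted a lower bound of order
$N\log\|\veu-\vel\|_\infty$, and conjectured that it can be strengthened and that
their algorithm is optimal. We attain the lower bound, and so disprove the
conjecture (Theorem~\ref{Separable}). For piecewise affine objectives over a
fixed bimatrix we again get time $O(n)$ (Theorem~\ref{Piecewise}). The blocks may
also be part of the input and differ between bricks (Theorem~\ref{Variable}).

The algorithm alternates between two operations. Suppose that an optimal solution
lies within distance $D$ of the current point. One operation shrinks the bounds
until the ranges of the variables add up to $O(D)$, without losing that optimal
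value. The other finds a point within distance $D/2$ of an optimal solution of
the shrunken program. A round costs $O(D)$, so the total cost is a geometric
series.

Several ingredients have earlier sources. The first operation extends the
selection of cheapest increments from sorted lists, by which Frederickson and
Johnson \cite{FJ} solve the one-row resource allocation problem. The second is a
dynamic program over partial sums, as in \cite{HOR}, arranged on a binary tree,
as in \cite{EHKKLO,HKLV}. We make it fast by imposing congruences on the partial
sums, and we bound the resulting error by a zero-sum theorem of Olson. Olson's
theorem was used for proximity bounds before, by Paat, Weismantel and Weltge
\cite{PWW}. The scaling in Section~\ref{etno} follows \cite{HS,HKLV}.

\section{Notation and preliminaries}\label{nap}

We develop the algorithm for the more general program
\begin{equation}\label{IP}
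\min\left\{f(\vex)\ :\ B\vex=\veb,\ \vel\leq\vex\leq\veu,\ \vex\in\Z^N\right\}.
\end{equation}
Here $B,\veb,\vel,\veu$ are integral, $\vel\leq\veu$ are finite, and
$f(\vex)=\sum_jf_j(x_j)$ with each $f_j:\R\to\R$ convex. An integer point is
{\em admissible} if it satisfies the bounds, and {\em feasible} if it also
satisfies the equations. The program is {\em centered} if $\zero$ is feasible; a
translation centers it at any known feasible point. We write $\|\cdot\|$ for the
$\ell_1$-norm and measure all distances in it. Logarithms are binary.

\begin{definition}
A {\em row tree of depth $d$} for $B$ is a rooted tree whose leaves are the
columns of $B$ and whose inner nodes, apart from the root, are the rows of $B$.
Each column must have at most $d$ rows above it, and these must include all rows
in which it is nonzero.
\end{definition}

Apart from zero rows, which we discard, a matrix has a row tree of depth $d$
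exactly when its {\em dual treedepth} is at most $d$. The matrix $A^{(n)}$ has
one of depth $r+s$. It starts with a path through the first $r$ rows, then
branches into one path of $s$ rows for each brick, and each of these paths ends
in the $t$ columns of its brick.

From now on $a,d\geq1$ are fixed, the entries of $B$ are at most $a$ in absolute
value, and $B$ is given with a row tree of depth $d$. Constants may depend on $a$
and $d$. The tree has at most $dN$ rows. We list the columns from left to right,
so that those below any node are consecutive. If we keep only some of the
columns, and the rows above them, we get a row tree of the submatrix, in time
linear in the number of columns kept.

Write $\vex\sqsubseteq\vey$ if $x_jy_j\geq0$ and $|x_j|\leq|y_j|$ for all $j$. A
sum is {\em conformal} if all its terms lie in one orthant. The {\em Graver
basis} $\G(B)$ is the set of $\sqsubseteq$-minimal nonzero integer vectors in the
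kernel of $B$. Every integer vector in the kernel is a conformal sum of elements
of $\G(B)$, with repetitions allowed. Every real vector in the kernel is a
conformal sum of at most $N$ positive multiples of circuits of $B$, and circuits
belong to $\G(B)$. See \cite[Chapter 3]{Onn} for these facts. Separable convexity
gives
\begin{equation}\label{Exchange}
f(\vex+\veh)+f(\vey-\veh)\ \leq\ f(\vex)+f(\vey)
\qquad\mbox{whenever }\ \veh\sqsubseteq\vey-\vex,
\end{equation}
and $\vex+\veh$ and $\vey-\veh$ satisfy the bounds if $\vex$ and $\vey$ do.

We need four more known results.

\begin{proposition}[Knop, Pilipczuk and Wrochna \cite{KPW}]\label{GraverBound}
Every element of $\G(B)$ has norm at most $g:=(2a+1)^{2^d-1}$.
\end{proposition}

\begin{proposition}[Olson \cite{Ols}]\label{Olson}
Every sequence of more than $\sum_k(2^{e_k}-1)$ elements of the finite group
$\bigoplus_k\Z/2^{e_k}\Z$ has a nonempty subsequence with sum zero.
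\end{proposition}

\begin{proposition}[Frederickson \cite{Fre}; see {\cite[Section 3]{KKZZ}}]
\label{Heap}
The $k$ smallest items of a possibly infinite heap-ordered tree of bounded degree
can be found in time $O(k)$. The algorithm uses items only by comparing them, and
it reaches a node only from its parent.
\end{proposition}

\begin{proposition}[Zemel \cite{Zem}, building on Megiddo \cite{Meg}]\label{Zemel}
Fix $r$. Let $F:\R^r\to\R$ be a sum of minima of affine functions, with $K$
affine functions in all. If $F$ is bounded above, then a maximizer can be found
with $O(K)$ arithmetic operations.
\end{proposition}

The last problem is the dual of the linear multiple choice knapsack problem with
$r$ side constraints, which is the setting of \cite{Zem}.

Time is the number of arithmetic operations, comparisons, roundings and oracle
queries. A {\em comparison oracle} tells whether $f(\vex)\leq f(\vey)$ for two
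admissible points. As in \cite{HOR,HKLV}, a query has unit cost. In
Lemma~\ref{Approximation} the queried points are specified by pointers into a
table and are not written out. This convention is not needed if each $f_j$ can be
evaluated, in particular if $f$ is linear: we then store the value of each table
entry, and a query is a comparison of two numbers.

\section{The algorithm}\label{ta}

We first construct the two operations described in the introduction and combine
them in Lemma~\ref{Iterations}. We then obtain a starting point from the linear
relaxation.

\subsubsection*{Approaching an optimal solution}

Congruences modulo powers of two move the optimum by an amount proportional to
the sum of the moduli.

\begin{lemma}\label{Congruences}
Let (\ref{IP}) be centered, let $\phi_1,\dots,\phi_K$ be integer linear forms,
and let $e_1,\dots,e_K\in\Z_+$. Let $\vey$ minimize $f$ among the feasible points
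with $\phi_k(\vey)\equiv0\pmod{2^{e_k}}$ for all $k$. Then some optimal solution
of (\ref{IP}) is within distance $g\sum_k(2^{e_k}-1)$ of $\vey$.
\end{lemma}

\begin{proof}
Let $\vey^*$ be an optimal solution nearest to $\vey$, and write $\vey^*-\vey$ as
a conformal sum of $P$ elements of $\G(B)$. Suppose that $P>\sum_k(2^{e_k}-1)$.
By Proposition~\ref{Olson}, some nonempty subsum $\veh$ satisfies all the
congruences. Then $\vey+\veh$ is feasible and satisfies them too, so
$f(\vey+\veh)\geq f(\vey)$. Now (\ref{Exchange}) gives
$f(\vey^*-\veh)\leq f(\vey^*)$. So $\vey^*-\veh$ is optimal and nearer to $\vey$,
a contradiction. Hence $P\leq\sum_k(2^{e_k}-1)$, and $\|\vey^*-\vey\|\leq gP$.
\end{proof}

\begin{lemma}\label{Approximation}
Fix $\varepsilon>0$. Given a centered program (\ref{IP}) and positive integers
$W_j\geq\max\{-l_j,u_j\}$ with sum $M$, we can find in time $O(M)$ a feasible
point within distance $\varepsilon M$ of an optimal solution.
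\end{lemma}

\begin{proof}
A {\em dyadic interval of level $\ell$} is an interval $[k2^\ell,(k+1)2^\ell)$
with $k\in\Z_+$. Going from left to right, give column $j$ the first dyadic
interval $I_j$ of level $\lceil\log W_j\rceil$ that lies to the right of those
already used. Each column advances the position by less than $4W_j$, so all the
$I_j$ lie in $[0,2^H)$ for some $H$ with $2^H<8M$. A {\em segment} is a dyadic
interval $J\subseteq[0,2^H)$ that contains some $I_j$. The segments form a binary
tree with leaves $I_j$, and at most $2^{H-\ell}$ of them have level $\ell$. The
set $C(J):=\{j:I_j\subseteq J\}$ consists of consecutive columns, and
$\sum_{j\in C(J)}W_j\leq2^\ell$ if $J$ has level $\ell$.

Call a row {\em closed} for $J$ if all the columns below it are in $C(J)$, and
{\em open} for $J$ if some are and some are not. An open row lies above the first
or the last column of $C(J)$. So there are at most $2d$ open rows, and they can
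be listed in constant time.

Put $\delta:=1/(8d)$ and $e_\ell:=\max\{0,\lfloor(1-\delta)\ell\rfloor-\kappa\}$,
where $\kappa\in\Z_+$ is a constant. For every segment $J$, of level $\ell$ say,
and every row $\rho$ open for $J$, impose the congruence
\begin{equation}\label{Grid}
\sum_{j\in C(J)}B_{\rho j}y_j\ \equiv\ 0\pmod{2^{e_\ell}}.
\end{equation}
By Lemma~\ref{Congruences}, a best feasible point satisfying these congruences is
within distance
$$g\sum_{\ell=0}^H2d\,2^{H-\ell}(2^{e_\ell}-1)
\ \leq\ 16dg\,M\,2^{-\kappa}\sum_{\ell\geq0}2^{-\delta\ell}$$
of an optimal solution. Choose $\kappa$ so that this is at most $\varepsilon M$.

It remains to compute such a point. A {\em partial solution} for $J$ is an
admissible point supported on $C(J)$ that satisfies the rows closed for $J$ and
the congruences of $J$ and of all segments inside $J$. Its {\em state} is the
tuple of left-hand sides of (\ref{Grid}) for $J$. Each of these is a multiple of
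$2^{e_\ell}$ of absolute value at most $a2^\ell$. Since
$\ell-e_\ell\leq\delta\ell+\kappa+1$, there are
$O(2^{2d\delta\ell})=O(2^{\ell/4})$ states. For each state that occurs we store a
partial solution with the least value of $f$.

At a leaf $I_j$ we try all $O(W_j)$ values of $y_j$. At any other segment, a
partial solution is a sum of partial solutions for its one or two children.
Whether such a sum is a partial solution, and what its state is, depends only on
the states of the terms. As $f$ is separable, it suffices to try all
$O(2^{\ell/2})$ combinations of stored terms, and to record the best ones by
pointers. All rows are closed for the root, so its only entry is the required
point. The total time is
$O\bigl(M+\sum_\ell2^{H-\ell}2^{\ell/2}\bigr)=O(M)$.
\end{proof}

\subsubsection*{Shrinking the bounds}

In this part (\ref{IP}) is centered. For a node $v$ of the row tree, let $C_v$ be
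the set of columns in the subtree rooted at $v$, and let $N_v:=|C_v|$. Let
$\vey^v$ agree with $\vey$ on $C_v$ and be zero elsewhere. Let $K_v$ be the set
of integer vectors $\vey$ supported on $C_v$ with $(B\vey)_\rho=0$ for every row
$\rho$ in that subtree, including $v$ itself if it is a row. If $\vey\in K_v$ and
$i$ is a child of $v$, then $\vey^i\in K_i$. If $\vey$ is feasible, then
$\vey^v\in K_v$ for every $v$.

\begin{definition}
A {\em step} of $v$ is a nonzero $\veh\in K_v$ with $\|\veh\|\leq g$. Its {\em
type} is the pair $(B\veh,\|\veh\|)$. A {\em margin} is a vector $\vem\in\Z_+^N$.
The {\em price} of $\veh$ at margin $\vem$ is
$$c_\vem(\veh)\ :=\ f(\vep+\veh)-f(\vep),
\qquad\mbox{where }\ p_j:=m_j\sign(h_j),$$
if $\vep+\veh$ is admissible, and is $\infty$ otherwise. We write
$\theta_v(\vem,\tau)$ for the least price of a step of $v$ of type $\tau$, and set
it to $\infty$ if there is no such step.
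\end{definition}

Thus $c_\vem(\veh)$ is the cost of taking the step $\veh$ after each variable $j$
in its support has already moved by $m_j$ in the same direction.

By Proposition~\ref{GraverBound}, applied to the submatrix that defines $K_v$,
every vector in $K_v$ is a conformal sum of steps of $v$. For a step $\veh$ of
$v$, the vector $B\veh$ is supported on the rows strictly above $v$. So the steps
of all the children of any one node have at most $q:=g(2ag+1)^d$ types in total.
The following properties are immediate from separable convexity.
\begin{itemize}
\item[(a)] The price is nondecreasing in $\vem$, and is additive over vectors
with disjoint supports.
\item[(b)] If $\vey$ is admissible, $c_\vem(\veh)<\infty$, and
$y_j\sign(h_j)\leq m_j$ on the support of $\veh$, then $\vey+\veh$ is admissible
and $f(\vey+\veh)-f(\vey)\leq c_\vem(\veh)$.
\item[(c)] If $\vey$ and $\vey+\veh$ are admissible and $y_j\sign(h_j)\geq m_j$
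on the support of $\veh$, then $c_\vem(\veh)\leq f(\vey+\veh)-f(\vey)$.
\end{itemize}

If $\veh$ and $\veh'$ have disjoint supports, then finite prices $c_\vem(\veh)$
and $c_{\vem'}(\veh')$ can be compared by querying the points $\vep+\vep'+\veh$
and $\vep+\vep'+\veh'$. These points have at most $2g$ nonzero entries. No other
queries are made in this part.

\begin{lemma}\label{Cheapest}
Given $v$ and $\vem$, we can compute in time $O(N_v)$, for each type $\tau$, a
list of $O(1)$ steps of $v$ of type $\tau$ and of finite price. The list contains
a step of price $\theta_v(\vem,\tau)$ whenever this value is finite. Given such
lists for two distinct siblings $i,i'$, we can compare $\theta_i(\vem,\tau)$ with
$\theta_{i'}(\vem',\tau)$ in constant time.
\end{lemma}

\begin{proof}
For the last statement, compare every step in one list with every step in the
other; their supports are disjoint.

We build the lists from the leaves up. A leaf has $2g$ steps, and we list those
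of finite price. At an inner node $v$, for each type $\tau'$, {\em mark} for
$\tau'$ the $g$ children $i$ with the least values $\theta_i(\vem,\tau')$, or all
the children if there are fewer. This takes time linear in the number of
children. List all steps of $v$ that are sums of listed steps of distinct marked
children. Since the height of the tree is at most $d+1$, the lists have bounded
size.

Let $\veh$ be a step of $v$ of type $\tau$ and of finite price
$\theta_v(\vem,\tau)$. Its nonzero parts $\veh^i$ are steps of at most $g$
children. Suppose that a part $\veh^i$ has type $\tau'$ and that $i$ is not
marked for $\tau'$. Then some child marked for $\tau'$ carries no part of $\veh$.
Replace $\veh^i$ by a cheapest step of type $\tau'$ of that child. This keeps the
type of $\veh$ and does not raise its price. After at most $g$ replacements all
parts lie in marked children, and we can replace each by a cheapest listed step
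of the same child and type. The result is in the list of $v$.
\end{proof}

We look for margins so large that any step beyond them can be replaced, at no
extra cost, at every point near the origin.

\begin{definition}
Let $\vey$ be admissible and let $c_\vem(\veh)<\infty$. A {\em substitute} for
$\veh$ at $\vey$ is an integer vector $\veh'$ such that $\vey+\veh'$ is admissible
and
$$B\veh'=B\veh,\qquad\|\veh'\|\leq\|\veh\|,\qquad
f(\vey+\veh')-f(\vey)\leq c_\vem(\veh).$$
The margin $\vem$ is {\em $\sigma$-robust for $v$} if every step of $v$ of finite
price has a substitute supported on $C_v$ at every admissible $\vey$ with
$\|\vey^v\|\leq\sigma$.
\end{definition}

By (a), a robust margin stays robust when it is enlarged. By (b), the margin
$\zero$ is $0$-robust for every node, and $m_j=\sigma$ is $\sigma$-robust for the
leaf $j$.

In the next two lemmas it is essential that the constants $C$ and $C'$ do not
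depend on $\Lambda$. The running times do depend on it.

\begin{lemma}\label{Margins}
There is a constant $C\geq1$ such that the following holds for every fixed
$\Lambda\geq1$. Given a node $v$ and an integer $\sigma\geq N_v/\Lambda$, we can
compute in time $O(\sigma)$ a $\sigma$-robust margin $\vem$ for $v$, supported on
$C_v$, with $\|\vem\|\leq C\sigma$. If $v$ is not a leaf, we also obtain integers
$k_i\geq0$ for its children $i$, with $\sum_ik_i\leq C\sigma$ and the following
property.
\begin{itemize}
\item[$(*)$] Let $\veh$ be a step of a child of $v$ with $c_\vem(\veh)<\infty$,
and let $\vey$ be admissible with $\|\vey^v\|\leq\sigma+g$. Then there is a child
$i'$ with $\|\vey^{i'}\|<k_{i'}$ such that $\veh$ has a substitute at $\vey$
supported on $C_{i'}$.
\end{itemize}
\end{lemma}

\begin{proof}
We use induction on the height of $v$, for all $\Lambda$ at once. Leaves were
treated above. Let $v$ be an inner node, and let $C_0$ be the constant for nodes
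of smaller height.

{\em Margins for the children.} For a child $i$ put
$$\sigma_{i,0}:=\lfloor\sigma N_i/N_v\rfloor,\qquad
\sigma_{i,e+1}:=2\sigma_{i,e}+1\quad(e\geq0).$$
We have $N_i\leq\Lambda(\sigma_{i,0}+1)$, so every nonzero $\sigma_{i,e}$ is at
least $N_i/(2\Lambda)$. By induction we can compute a $\sigma_{i,e}$-robust margin
for $i$ of norm at most $C_0\sigma_{i,e}$; when $\sigma_{i,e}=0$ we take $\zero$.
Let $\vem_{i,e}$ be the sum of these margins for the indices $0,\dots,e$. It is
$\sigma_{i,e}$-robust for $i$, it is nondecreasing in $e$, and
$\|\vem_{i,e}\|\leq2C_0\sigma_{i,e}$. Computing $\vem_{i,0},\dots,\vem_{i,e}$,
together with their lists from Lemma~\ref{Cheapest}, takes time
$O(1+\sigma_{i,e})$.

For an integer $k\geq0$, let $\vem_i[k]:=\vem_{i,e}$, where $e$ is the least index
with $\sigma_{i,e}\geq k$. Then $\sigma_{i,e}\leq\sigma_{i,0}+2k$. Hence
$\vem_i[k]$ is $k$-robust for $i$,
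\begin{equation}\label{Size}
\|\vem_i[k]\|\ \leq\ 2C_0(\sigma_{i,0}+2k),
\end{equation}
and $\vem_i[0],\dots,\vem_i[k]$ are available after time $O(1+\sigma_{i,0}+k)$. We
compute these margins only when they are needed.

{\em Selection.} Fix a type $\tau$. Consider the items $(i,k)$, where $i$ is a
child and $k\geq0$, and give $(i,k)$ the value $\theta_i(\vem_i[k],\tau)$. Order
the items by value, then by $i$, then by $k$. By (a), the items of one child are
ordered by $k$. Items of distinct children are compared by Lemma~\ref{Cheapest}.

Arrange the items $(i,0)$ in a binary heap, in time $O(N_v)=O(\sigma)$, and hang
each item $(i,k+1)$ below $(i,k)$. Use Proposition~\ref{Heap} to select the
$\sigma+g+1$ smallest items. Suppose that the last item of child $i$ to be reached
is $(i,s_i)$. Then $\sum_is_i=O(\sigma)$, so the margins that were needed cost
$\sum_iO(1+\sigma_{i,0}+s_i)=O(\sigma)$ in total.

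Let $k_i(\tau)$ be the number of selected items of child $i$. Do this for all
types, and put
$$k_i:=\max_\tau k_i(\tau),\qquad\vem:=\sum_i\vem_i[k_i].$$
Then $\sum_ik_i\leq q(\sigma+g+1)\leq q(g+2)\sigma$. By (\ref{Size}),
$\|\vem\|\leq2C_0(1+2q(g+2))\sigma$. These bounds do not involve $\Lambda$, and
the total time is $O(\sigma)$.

{\em Proof of $(*)$.} Let $\veh$ be a step of the child $i$, of type $\tau$. The
item $(i,k_i)$ was not selected for $\tau$, and its value is at most
$c_\vem(\veh)$. So every item selected for $\tau$ has value at most
$c_\vem(\veh)$. Since
$$\sum_{i'}k_{i'}(\tau)\ =\ \sigma+g+1\ >\ \|\vey^v\|\ =\ \sum_{i'}\|\vey^{i'}\|,$$
there is a child $i'$ with $k:=\|\vey^{i'}\|<k_{i'}(\tau)\leq k_{i'}$. The item
$(i',k)$ was selected. Hence $i'$ has a step of type $\tau$ whose price at margin
$\vem_{i'}[k]$ is at most $c_\vem(\veh)$. That margin is $k$-robust for $i'$, so
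this step has a substitute at $\vey$ supported on $C_{i'}$. It is also a
substitute for $\veh$.

{\em Robustness.} Let $\veh$ be a step of $v$ of finite price, and let $\vey$ be
admissible with $\|\vey^v\|\leq\sigma$. Apply $(*)$ to the nonzero parts $\veh^i$
one after another, each time adding the substitute to $\vey$. The substitutes have
total norm at most $\|\veh\|\leq g$, so the hypothesis of $(*)$ holds throughout.
By (a), their sum is a substitute for $\veh$ at the original point.
\end{proof}

\begin{lemma}\label{Shrinking}
There is a constant $C'\geq1$ such that the following holds for every fixed
$\Lambda\geq1$. Given a centered program (\ref{IP}) and an integer
$D\geq N/\Lambda$, we can compute in time $O(D)$ integers $W_j\geq0$ with
$\sum_jW_j\leq C'D$ and the following property. If some optimal solution has norm
at most $D$, then some optimal solution satisfies $|y_j|\leq W_j$ for all $j$.
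\end{lemma}

\begin{proof}
Replace $f$ by $f(\vey)+\eta\|\vey\|+\sum_j\eta^{j+1}y_j$ for a sufficiently small
$\eta>0$. This function is separable convex, and it orders the admissible points
lexicographically by $(f(\vey),\|\vey\|,y_1,\dots,y_N)$. So we never need the
number $\eta$, and a query on points with at most $2g$ nonzero entries still takes
constant time. The new program has a unique optimal solution $\vey^*$, which is an
optimal solution of least norm of the old one.

We assign integers $D_v$ to the nodes from the top down, starting with $D$ at the
root. If $D_v=0$, all nodes below $v$ get $0$. At any other inner node $v$, apply
Lemma~\ref{Margins} with $\sigma:=D_v$, and for each child $i$ put
$$D_i\ :=\ g\left(\|\vem^i\|+k_i\right)+\lfloor D_vN_i/N_v\rfloor.$$
A nonzero $D_i$ is at least $D_vN_i/(2N_v)$. So the ratio $N_v/D_v$ at most
doubles from a node to its child, and Lemma~\ref{Margins} always applies with
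$2^{d+1}\Lambda$ in place of $\Lambda$. Also $\sum_iD_i\leq(2gC+1)D_v$. Hence the
total time is $O(D)$, and the numbers $W_j:=D_j$ at the leaves add up to at most
$C'D$, where $C':=(2gC+1)^{d+1}$.

Assume that $\|\vey^*\|\leq D$. We show that $\|(\vey^*)^v\|\leq D_v$ for every
node $v$, which proves the lemma. Suppose that this holds for an inner node $v$
with $D_v>0$, and let $i$ be a child of $v$. Write
$(\vey^*)^i=\veh_1+\dots+\veh_P$ as a conformal sum of steps of $i$. It suffices
to prove that $P\leq\|\vem^i\|+k_i$. Suppose otherwise.

Call an index $\nu$ {\em early} if, for some $j$ in the support of $\veh_\nu$, the
$j$-th entry of $\veh_1+\dots+\veh_{\nu-1}$ has absolute value less than $m_j$.
Each column $j\in C_i$ makes at most $m_j$ indices early, so some index $\nu$ is
not early. Put $\veh:=\veh_\nu$ and $\vey:=\vey^*-\veh$. Then $\vey$ is
admissible, and (c) gives $c_\vem(\veh)\leq f(\vey^*)-f(\vey)$. Moreover,
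$\|\vey^v\|\leq D_v$ and $\|\vey^i\|\geq P-1\geq k_i$. So $(*)$ provides a
substitute $\veh'$ for $\veh$ at $\vey$, supported on $C_{i'}$ for a child
$i'\neq i$. The point $\vey+\veh'$ is feasible, it differs from $\vey^*$ on $C_i$,
and $f(\vey+\veh')\leq f(\vey^*)$. This contradicts the uniqueness of $\vey^*$.
\end{proof}

\subsubsection*{Reaching an optimal solution}

We now alternate the two operations.

\begin{lemma}\label{Iterations}
Given a feasible point $\vex$ of (\ref{IP}) and an integer $D\geq0$, we can
compute in time $O(N+D)$ a feasible point at distance $O(N+D)$ from $\vex$. This
point is optimal provided that some optimal solution is within distance $D$ of
$\vex$.
\end{lemma}

\begin{proof}
Replace $D$ by $\max\{D,N\}$, and repeat the following round until $D=0$ or no
column is left.
\begin{enumerate}
\item Center the program at the current point, and apply Lemma~\ref{Shrinking}
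with $\Lambda:=3C'$.
\item Add the bounds $|y_j|\leq W_j$, and delete the columns with $W_j=0$.
\item Move to the point given by Lemma~\ref{Approximation} with
$\varepsilon:=1/(2C')$, and replace $D$ by $\lfloor D/2\rfloor$.
\end{enumerate}
After step 2 at most $C'D$ columns remain, and $C'D\leq3C'\lfloor D/2\rfloor$ for
$D\geq2$. So Lemma~\ref{Shrinking} applies in every round. A round takes time
$O(D)$ and moves the point by at most $C'D$. Summing over the rounds gives the
bounds on time and distance.

Suppose that a round starts within distance $D$ of an optimal solution. Then step
2 keeps the optimal value, and step 3 ends within distance $D/2$ of an optimal
solution of the restricted program. Distances are integers, so the hypothesis
holds again for the next round. Hence the last point is optimal.
\end{proof}

To find feasible points we use the usual auxiliary program. For an admissible
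point $\vex_0$, with residual $\vez_0:=\veb-B\vex_0$, it is
\begin{equation}\label{Auxiliary}
\min\left\{\|\vez\|\ :\ B\vex+\vez=\veb,\ \vel\leq\vex\leq\veu,\
\vez\sqsubseteq\vez_0,\ \vex,\vez\mbox{ integral}\right\}.
\end{equation}
This is a program of the form (\ref{IP}) with the same $a$ and $d$, because the
column of $z_\rho$ can be hung directly below the row $\rho$. It has at most
$(d+1)N$ columns, and $(\vex_0,\vez_0)$ is feasible in it. Its optimal value is
zero exactly when (\ref{IP}) is feasible.

The {\em relaxation} of (\ref{IP}) is the same problem over $\R^N$.

\begin{lemma}\label{Rounding}
Given an optimal solution $\bar\vex$ of the relaxation, we can solve (\ref{IP}),
or determine that it is infeasible, in time $O(N)$.
\end{lemma}

\begin{proof}
We start with the proximity argument of \cite{HKW}. Suppose that (\ref{IP}) is
feasible, and let $\vex^*$ be an optimal solution nearest to $\bar\vex$. Write
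$\bar\vex-\vex^*$ as a conformal sum of at most $N$ terms $\alpha_\nu\veh_\nu$
with $\alpha_\nu>0$ and $\veh_\nu\in\G(B)$. If some $\alpha_\nu\geq1$, then
$\bar\vex-\veh_\nu$ is feasible in the relaxation, and (\ref{Exchange}) shows that
$\vex^*+\veh_\nu$ is a nearer optimal solution. Hence all $\alpha_\nu<1$ and
$\|\bar\vex-\vex^*\|\leq gN$.

Let $\vex_0:=\lfloor\bar\vex\rfloor$, so that $\|\vez_0\|\leq adN$. If (\ref{IP})
is feasible, then $(\vex^*,\zero)$ is optimal in (\ref{Auxiliary}) and is within
distance $D:=(g+1+ad)N$ of $(\vex_0,\vez_0)$. Apply Lemma~\ref{Iterations} to
(\ref{Auxiliary}) with this $D$. If the output has $\vez\neq\zero$, then
(\ref{IP}) is infeasible. Otherwise we have a feasible point of (\ref{IP}) at
distance $O(N)$ from $\vex_0$, and so from $\vex^*$. A second application of
Lemma~\ref{Iterations} finishes the proof.
\end{proof}

Only the next lemma needs bricks of bounded size. Its use of edge directions
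follows \cite{OR}.

\begin{lemma}\label{Relaxation}
For every fixed bimatrix $A$, we can solve the relaxation of (\ref{NIP}), or
determine that it is infeasible, in time $O(n)$.
\end{lemma}

\begin{proof}
Write $\veb=(\veb^0,\veb^1,\dots,\veb^n)$ and
$P_i:=\{\vex\in\R^t:A_2\vex=\veb^i,\ \vel^i\leq\vex\leq\veu^i\}$. The vertices of
each $P_i$ can be listed in constant time, and we may assume that no $P_i$ is
empty.

We claim that, given nonempty faces $F_i$ of the $P_i$, we can find in time $O(n)$
points $\vex^i\in F_i$ with $\sum_iA_1\vex^i=\veb^0$, or determine that there are
none. Every edge of $F_i$ is parallel to a circuit of $A_2$. Hence every edge of
the Minkowski sum $Q:=\sum_iA_1F_i$ is parallel to a vector in the fixed set
$Z:=\{\vez\in\Z^r:0<\|\vez\|_\infty\leq ag\}$. Choose one vector $\vecc$ in each
open cell of the arrangement of hyperplanes orthogonal to the elements of $Z$.
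The normal cone of a vertex of $Q$ is full-dimensional and is bounded by
hyperplanes of this arrangement. So every vertex of $Q$ is the unique minimizer
over $Q$ of one of the chosen vectors.

For each chosen $\vecc$, let $\vex^i(\vecc)$ be a vertex of $F_i$ that minimizes
$\vecc A_1\vex$. Then $Q$ is the convex hull of the $O(1)$ points
$\sum_iA_1\vex^i(\vecc)$. A linear program of constant size either writes $\veb^0$
as a convex combination of these points or shows that $\veb^0\notin Q$. In the
first case the same combination of the $\vex^i(\vecc)$ gives $\vex^i$. This proves
the claim.

The claim with $F_i:=P_i$ decides whether the relaxation is feasible. If it is,
Proposition~\ref{Zemel} yields in time $O(n)$ a maximizer $\lambda^*$ of the
Lagrangian dual function
$$\lambda\ \longmapsto\ \lambda\veb^0+\sum_{i=1}^n
\min\left\{(\vew^i-\lambda A_1)\vex\ :\ \vex\mbox{ is a vertex of }P_i\right\}.$$
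Let $F_i$ be the face of $P_i$ that minimizes $\vew^i-\lambda^*A_1$. By linear
programming duality, the optimal solutions of the relaxation are exactly the
points with $\vex^i\in F_i$ for all $i$ and $\sum_iA_1\vex^i=\veb^0$. The claim
finds one.
\end{proof}

Our main theorem follows.

\begin{theorem}\label{Main}
For every fixed integer $(r,s)\times t$ bimatrix $A$ there is a deterministic
algorithm that, given $n$, $\vew,\vel,\veu\in\Z^{nt}$ and $\veb\in\Z^{r+ns}$,
solves
$$\min\left\{\vew\vex\ :\ A^{(n)}\vex=\veb,\ \vel\leq\vex\leq\veu,\
\vex\in\Z^{nt}\right\},$$
or determines that it is infeasible, with $O(n)$ arithmetic operations.
\end{theorem}

\begin{proof}
Solve the relaxation by Lemma~\ref{Relaxation}. If it is feasible, apply
Lemma~\ref{Rounding} with $B:=A^{(n)}$, $N:=nt$ and $d:=r+s$.
\end{proof}

\section{Extensions to nonlinear objectives}\label{etno}

\subsubsection*{Separable convex objectives}

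For an objective given by a comparison oracle, the running time must depend on the
bounds. Put
$$R\ :=\ \sum_{j=1}^N\log(2+u_j-l_j)\ \leq\ N\log(2+\|\veu-\vel\|_\infty).$$
The following counting argument is essentially the one in \cite{HKLV}. Any
feasible point $\vex_0$ is the unique minimizer of the separable convex function
$\|\vex-\vex_0\|$. So in the worst case the number of queries is at least the
logarithm of the number of feasible points. For $B=0$ and $\veb=\zero$ this is
$\sum_j\log(1+u_j-l_j)$. Together with the time for reading the input, this gives
a lower bound $\Omega(R)$ for every choice of $\vel$ and $\veu$. The next theorem
matches it.

\begin{theorem}\label{Separable}
Fix $a$ and $d$. Let $B$ have entries at most $a$ in absolute value and be given
with a row tree of depth $d$, and let $f$ be a separable convex function given by
a comparison oracle. Then (\ref{IP}) can be solved, or found to be infeasible,
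deterministically in time $O(R)$. In particular, $n$-fold programs with a fixed
bimatrix and a separable convex objective can be solved in time
$O(n\log(2+\|\veu-\vel\|_\infty))$.
\end{theorem}

\begin{proof}
Suppose first that a feasible point is known, and center the program there. For
$k\geq0$ let $S_k:=\{j:u_j-l_j\geq2^k\}$, and let $\Pi_k$ be the program
restricted to points of $2^k\Z^N$. The admissible points of this lattice vanish
outside $S_k$. The substitution $\vex=2^k\vey$ therefore turns $\Pi_k$ into a
centered program of the form (\ref{IP}) on the columns $S_k$. In the variables
$\vey$, the program $\Pi_{k+1}$ is $\Pi_k$ with the congruences
$y_j\equiv0\pmod2$ for $j\in S_k$. By Lemma~\ref{Congruences}, an optimal solution
of $\Pi_{k+1}$ is within distance $g|S_k|$, in these variables, of an optimal
solution of $\Pi_k$. So Lemma~\ref{Iterations} leads from the one to an optimal
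solution of $\Pi_k$ in time $O(|S_k|)$.

Compute the sets $S_0,S_1,\dots$, each from the preceding one, until $S_k$ is
empty. For that $k$ the point $\zero$ is optimal in $\Pi_k$. Then descend to
$\Pi_0$, which is the given program. The total time is
$O(N+\sum_k|S_k|)=O(R)$.

To find a feasible point, take $\vex_0:=\vel$ and $\vez_0:=\veb-B\vel$. If
$|(\vez_0)_\rho|>a\sum_{j\in C_\rho}(u_j-l_j)$ for some row $\rho$, the program is
infeasible. Otherwise every row satisfies
$$\log(2+|(\vez_0)_\rho|)\ \leq\ \log a+\sum_{j\in C_\rho}\log(2+u_j-l_j).$$
Each column lies below at most $d$ rows, and $N\leq R$. So the quantity $R$ of the
auxiliary program (\ref{Auxiliary}) is within a constant factor of that of
(\ref{IP}). We solve (\ref{Auxiliary}) by the first part of the proof.
\end{proof}

Theorem~\ref{Separable} improves the bound of \cite{HKLV} by a factor of $\log N$
and removes its dependence on $\veb$. Hence that algorithm is not optimal, and the
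lower bound cannot be strengthened for bounded dual treedepth.

\subsubsection*{Separable convex piecewise affine objectives}

As in \cite{HOR}, call $f$ {\em $p$-piecewise affine} if each interval $[l_j,u_j]$
is divided at integer points into at most $p$ given intervals, on each of which
$f_j$ is a given affine function. For this class the bound in \cite{HOR} is
$O(n^3L)$.

\begin{theorem}\label{Piecewise}
For every fixed $p$ and bimatrix $A$, the $n$-fold program over $A$ with a
separable convex $p$-piecewise affine objective can be solved with $O(n)$
arithmetic operations.
\end{theorem}

\begin{proof}
Write $x_j=l_j+x_{j,1}+\dots+x_{j,p}$. Let $x_{j,k}$ range from zero to the length
of the $k$-th interval, which may be zero, and let its cost be the slope on that
interval. By convexity, a cheapest way to represent a given $x_j$ is to fill the
intervals from left to right, and this costs $f_j(x_j)-f_j(l_j)$. We obtain an
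equivalent linear $n$-fold program over the bimatrix in which each column of $A$
is repeated $p$ times. Apply Theorem~\ref{Main}.
\end{proof}

\section{Some consequences}\label{sc}

The two applications given in \cite[Section 5]{HOR} now take linear time.

\subsubsection*{Multicommodity transportation}

There are $m$ suppliers, $n$ consumers and $l$ commodities, with a given supply
$s^i_k$ and demand $c^j_k$ of each commodity $k$. We choose the amount
$x^j_{i,k}\in\Z_+$ of commodity $k$ to ship from $i$ to $j$, so as to meet all
supplies and demands. The load $y^j_i:=\sum_kx^j_{i,k}$ may not exceed a capacity
$u_{i,j}$, and it incurs a convex cost $f_{i,j}(y^j_i)$. The total cost is to be
minimized.

\begin{corollary}
For fixed $l,m,p$, this problem can be solved in time $O(n)$ if the costs are
$p$-piecewise affine. For arbitrary convex costs given by an oracle, it can be
solved in time $O(\sum_{i,j}\log(2+u_{i,j}))$.
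\end{corollary}

\begin{proof}
Let brick $j$ consist of the variables $x^j_{i,k}$ and $y^j_i$, each bounded by
$0$ and $u_{i,j}$. The first block expresses $\sum_jx^j_{i,k}=s^i_k$. The second
expresses $\sum_ix^j_{i,k}=c^j_k$ and $\sum_kx^j_{i,k}-y^j_i=0$. The bimatrix
depends only on $l$ and $m$, so Theorems~\ref{Piecewise} and~\ref{Separable}
apply.
\end{proof}

\subsubsection*{Entry bounds in multiway tables}

To judge whether the published sums of a table disclose one of its entries, one
computes the least and the greatest value that this entry can take.

\begin{corollary}
Fix $m_1,\dots,m_k$. Given all line sums of a nonnegative integer table of format
$n\times m_1\times\dots\times m_k$, we can compute in time $O(n)$ the minimum and
the maximum of any specified entry over all such tables with these sums.
\end{corollary}

\begin{proof}
Take the $n$ layers as bricks. The first block is an identity matrix and gives the
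sums along the long direction. The second block gives the line sums inside a
layer. Bound every variable by $0$ and the largest given sum, and apply
Theorem~\ref{Main} twice.
\end{proof}

\section{Blocks with variable entries}\label{sobwve}

It is shown in \cite[Section 6]{HOR} that, for fixed block dimensions, the running
time is polynomial in the largest entry of $A$. This remains true of the linear
time algorithm.

\begin{theorem}\label{Variable}
For all fixed $r,s,t,p$ there is a constant $c$ with the following property.
Consider $n$-fold programs with a separable convex $p$-piecewise affine objective,
in which each brick has its own $(r,s)\times t$ bimatrix with entries at most $a$
in absolute value. They can be solved with $O(a^cn)$ arithmetic operations.
\end{theorem}

\begin{proof}
As in Theorem~\ref{Piecewise}, we may assume that the objective is linear. The
matrix still has a row tree of depth $d=r+s$. The proof of Lemma~\ref{Relaxation}
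holds with the blocks of brick $i$ in place of $A_1$ and $A_2$, since the set $Z$
depends only on $r$, $a$ and $g$. It remains to follow the dependence on $a$.

For fixed $d$, the numbers $g$ and $q$ are polynomial in $a$. The lists in
Lemma~\ref{Cheapest} may be longer than that. But prices can now be computed, so
we keep just one cheapest step of each type. To find these at an inner node $v$,
scan its children. For each pair $(B\veh,\|\veh\|)$ with $\|\veh\|\leq g$,
maintain a cheapest sum $\veh$ of steps of distinct scanned children. At the end,
keep the sums that are steps of $v$. This takes time polynomial in $g$ and $q$ per
child.

The constants $C$, $C'$, $\Lambda$, $1/\varepsilon$ and $2^\kappa$ are bounded by
polynomials in $a,g,q$ whose degrees depend only on $d$. Since the recursion in
Lemma~\ref{Margins} has depth at most $d+1$, so are the constants in the running
times of Lemmas~\ref{Approximation}--\ref{Rounding}. Finally, the arrangement in
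Lemma~\ref{Relaxation} consists of polynomially many hyperplanes in fixed
dimension. Its cells can be enumerated, and the linear program with $r+1$
equations can be solved, in time polynomial in $a$.
\end{proof}

\section{Remaining questions}

Theorems~\ref{Main} and~\ref{Separable} are optimal up to constant factors, but we
have not tried to make those factors small. The results do not improve the
dependence on $r$, $s$ and $a$ obtained in \cite{CEHRW}.

For linear objectives with variable $t$, or more generally with bounded dual
treedepth, we prove the bound $O(R)$. We do not prove a bound $O(N)$ independent
of the numbers. By Lemma~\ref{Rounding}, such a bound would follow from an $O(N)$
algorithm for the linear programming relaxation, which we leave open.

\begin{thebibliography}{99}

\bibitem{CMZ}
Chen, L., Mao, Y., Zhang, G.:
Bounded integer programming in almost $N^{2d}$ time.
arXiv:2610.25955 (2026)

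\bibitem{CEHRW}
Cslovjecsek, J., Eisenbrand, F., Hunkenschr\"oder, C., Rohwedder, L.,
Weismantel, R.:
Block-structured integer and linear programming in strongly polynomial and near
linear time. SODA 2021; arXiv:2002.07745

\bibitem{CKLPP}
Cslovjecsek, J., Kouteck\'y, M., Lassota, A., Pilipczuk, M., Polak, A.:
Parameterized algorithms for block-structured integer programs with large entries.
TheoretiCS (2025), Article 15

\bibitem{DHOW}
De Loera, J.A., Hemmecke, R., Onn, S., Weismantel, R.:
N-fold integer programming.
Discrete Optim. 5 (2008) 231--241

\bibitem{EHK}
Eisenbrand, F., Hunkenschr\"oder, C., Klein, K.-M.:
Faster algorithms for integer programs with block structure. ICALP 2018

\bibitem{EHKKLO}
Eisenbrand, F., Hunkenschr\"oder, C., Klein, K.-M., Kouteck\'y, M., Levin, A.,
Onn, S.:
An algorithmic theory of integer programming. arXiv:1904.01361 (2019)

\bibitem{EW}
Eisenbrand, F., Weismantel, R.:
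Proximity results and faster algorithms for integer programming using the Steinitz
lemma. ACM Trans. Algorithms 16 (2020)

\bibitem{Fre}
Frederickson, G.N.:
An optimal algorithm for selection in a min-heap.
Inform. and Comput. 104 (1993) 197--214

\bibitem{FJ}
Frederickson, G.N., Johnson, D.B.:
The complexity of selection and ranking in $X+Y$ and matrices with sorted columns.
J. Comput. System Sci. 24 (1982) 197--208

\bibitem{HKW}
Hemmecke, R., K\"oppe, M., Weismantel, R.:
Graver basis and proximity techniques for block-structured separable convex
integer minimization problems. Math. Program. 145 (2014) 1--18

\bibitem{HOR}
Hemmecke, R., Onn, S., Romanchuk, L.:
N-fold integer programming in cubic time.
Math. Program. 137 (2013) 325--341; section numbers refer to arXiv:1101.3267

\bibitem{HS}
Hochbaum, D.S., Shanthikumar, J.G.:
Convex separable optimization is not much harder than linear optimization.
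J. ACM 37 (1990) 843--862

\bibitem{HKLV}
Hunkenschr\"oder, C., Kouteck\'y, M., Levin, A., Vu, T.A.:
(Near)-optimal algorithms for sparse separable convex integer programs.
arXiv:2505.22212 (2025)

\bibitem{JLR}
Jansen, K., Lassota, A., Rohwedder, L.:
Near-linear time algorithm for $n$-fold ILPs via color coding.
SIAM J. Discrete Math. 34 (2020) 2282--2299

\bibitem{JOW}
Jansen, K., Ohnesorge, F., Wambsganz, C.:
A fixed-parameter algorithm for 4-block integer programming.
arXiv:2609.23711 (2026)

\bibitem{KKZZ}
Kaplan, H., Kozma, L., Zamir, O., Zwick, U.:
Selection from heaps, row-sorted matrices and $X+Y$ using soft heaps.
SOSA 2019; arXiv:1802.07041

\bibitem{KPW}
Knop, D., Pilipczuk, M., Wrochna, M.:
Tight complexity lower bounds for integer linear programming with few constraints.
STACS 2019; arXiv:1811.01296

\bibitem{KLL}
Kouteck\'y, M., Lassota, A., Ligthart, K.:
4-block integer programming is in FPT. arXiv:2609.26746 (2026)

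\bibitem{KLO}
Kouteck\'y, M., Levin, A., Onn, S.:
A parameterized strongly polynomial algorithm for block structured integer
programs. ICALP 2018

\bibitem{Lig}
Ligthart, K.:
Value functions of separable convex integer programs are periodically convex.
arXiv:2606.30330 (2026)

\bibitem{Meg}
Megiddo, N.:
Linear programming in linear time when the dimension is fixed.
J. ACM 31 (1984) 114--127

\bibitem{Ols}
Olson, J.E.:
A combinatorial problem on finite abelian groups, I.
J. Number Theory 1 (1969) 8--10

\bibitem{Onn}
Onn, S.: Nonlinear Discrete Optimization.
European Mathematical Society (2010)

\bibitem{OR}
Onn, S., Rothblum, U.G.:
Convex combinatorial optimization.
Discrete Comput. Geom. 32 (2004) 549--566

\bibitem{PWW}
Paat, J., Weismantel, R., Weltge, S.:
Distances between optimal solutions of mixed-integer programs.
Math. Program. 179 (2020) 455--468

\bibitem{Zem}
Zemel, E.:
An $O(n)$ algorithm for the linear multiple choice knapsack problem and related
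problems. Inform. Process. Lett. 18 (1984) 123--128

\end{thebibliography}

\end{document}
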